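\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\T}{\mathcal T}
\newcommand{\HH}{\mathfrak H}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Hom}{Hom}
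\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ima}{Im}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}}

\title{On the superrigidity of the symplectic representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Through its action on homology, the mapping class group $\Mod(S_g)$ maps onto a lattice in $\PSp(2g,\R)$, a simple Lie group of real rank $g$. For $g\ge 100$ we prove that this is its only Zariski-dense homomorphism to a noncompact adjoint simple Lie group of real rank at most $g^2/100$. The dimension of the target is arbitrary. It follows that $g$ is the least rank of a symmetric space of noncompact type on which $\Mod(S_g)$ acts without a fixed point. It also follows that every nonconstant holomorphic map from the moduli space of curves to a Hermitian locally symmetric space of rank at most $g^2/100$ comes from the period map. The proof combines restriction to complementary subsurfaces with a first-order computation along the boundary of the moduli space.
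\end{abstract}

\maketitle

\section{Introduction}

Let $S_g$ be a closed oriented surface of genus $g$, with mapping class group $\Mod(S_g)$ and Teichm\"uller space $\T_g$. The action on $H_1(S_g,\Z)$ gives the \emph{symplectic representation}
\[ \Psi:\Mod(S_g)\to\PSp(2g,\R). \]
Through $\Psi$ the group acts on Siegel space $\HH_g$, a symmetric space of rank $g$, and the period map $J:\T_g\to\HH_g$ is equivariant.

By Margulis superrigidity, the lattice $\Sp(2g,\Z)$, $g\geq 2$, has only one Zariski-dense homomorphism to a noncompact adjoint simple Lie group. The mapping class group has many: Galois conjugates of quantum representations are Zariski dense in groups $\PU(p,q)$ \cite{LW,MR}. So one asks how large the target must be before something other than $\Psi$ appears.

The known answers measure the target by its dimension. Linear representations of $\Mod(S_g)$ are trivial in dimension less than $2g$ by Franks--Handel \cite{FH}, and trivial or symplectic in dimension $2g$ by Korkmaz \cite{Kor}. Kaufmann--Salter--Zhang--Zhong \cite{KSZZ} carry the classification up to dimension $3g-3$, and Brevidelli \cite{Bre} studies kernels up to dimension $g(g-1)$. Bridson \cite{Bri2} proves fixed point theorems for actions on $\mathrm{CAT}(0)$ spaces of dimension less than $g$.

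\para{Real rank.} The invariant that governs superrigidity for lattices is the real rank. A bound on the rank gives no bound on the dimension, so the results above leave open even the rank one groups $\SU(1,n)$ and $\Sp(1,n)$ when $n$ is large. We settle the problem in a range of ranks that is quadratic in $g$.

\begin{theorem}[\textbf{Superrigidity of $\Psi$}]\label{thm:main}
Let $g\ge100$. Let $G$ be a connected, noncompact, simple real Lie group with trivial center and real rank at most $g^2/100$. If $\rho:\Mod(S_g)\to G$ has Zariski-dense image, then there is an isomorphism $G\cong\PSp(2g,\R)$ that carries $\rho$ to $\Psi$.
\end{theorem}

Zariski closures are always taken over $\R$.

\begin{cor}\label{cor:fix}
Let $g\ge 100$. Every isometric action of $\Mod(S_g)$ on a symmetric space of noncompact type and rank less than $g$ has a fixed point.
\end{cor}

The action on $\HH_g$ shows that the bound on the rank in Corollary \ref{cor:fix} is sharp.

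\para{Maps to locally symmetric spaces.} Let $\M_g=\T_g/\Mod(S_g)$. Farb \cite{Farb} proved that the period map is the only nonconstant holomorphic orbifold map $\M_g\to\mathcal A_h$ with $h\le g$, and Morris \cite{Mor} classified such maps for $h\le 2g-1$. Theorem \ref{thm:main} lets us replace $\mathcal A_h$ by any Hermitian locally symmetric space in our range of ranks.

\begin{theorem}[\textbf{Rigidity of $J$}]\label{thm:holo}
Let $g\ge100$, and let $D$ be a bounded symmetric domain of rank at most $g^2/100$. Let $F:\T_g\to D$ be a nonconstant holomorphic map, equivariant for some homomorphism $\Mod(S_g)\to\Aut(D)$. Then $F=\iota\circ J$ for a totally geodesic holomorphic embedding $\iota:\HH_g\to D$.
\end{theorem}

\para{Hermitian representations.} We deduce Theorem \ref{thm:main} from a statement about projective representations. All representations are complex and finite dimensional. We call one \emph{unitary} if its image is relatively compact.

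\begin{theorem}\label{thm:herm}
Let $g\ge100$ and let $\rho:\Mod(S_g)\to\PGL(V)$ be irreducible. Suppose that $\dim V\le g^2/40$, or that $\rho$ takes values in $\PU(p,q)$ with $\min(p,q)\le g^2/40$. Then $\rho$ is unitary or projectively equivalent to $H_1(S_g,\C)$.
\end{theorem}

The harder case is that of Dehn twists of finite order. There we obtain an exponential bound. Quantum representations of a fixed level have dimension exponential in $g$, so this order of growth cannot be improved.

\begin{theorem}[\textbf{Twists of finite order}]\label{thm:finite}
Let $g\ge20$. Let $\rho:\Mod(S_g)\to\PGL(V)$ be irreducible and not unitary, and suppose that nonseparating Dehn twists have images of finite order. Then some element of the image, lifted to $\SL(V)$, has at least $2^{(g-7)/6}$ eigenvalues of modulus greater than one, counted with multiplicity.
\end{theorem}

Both proofs use the following vanishing theorem, which is proved in the appendix. We write $\Sigma_h^n$ for the compact oriented surface of genus $h$ with $n$ boundary components.

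\begin{theorem}\label{thm:H1}
Let $h\ge8$ and $n\ge0$. Then $H^1(\Mod(\Sigma_h^n),U)=0$ for every unitary linear representation $U$.
\end{theorem}

\begin{remark}\label{rem:ivanov}
By Shapiro's lemma, every finite-index subgroup of $\Mod(\Sigma_h^n)$ then has finite abelianization. This is Ivanov's conjecture in genus at least $8$. See \cite[\S1]{Hol} for its history and for Fu's counterexample in genus $3$ with a marked point.
\end{remark}

\para{Strategy of proof.} The argument has a topological part and a holomorphic part.
\begin{enumerate}
\item In Section \ref{sec:top} we treat twists of infinite order. Following Franks--Handel and Korkmaz, we let the complement of a curve act on subspaces attached to its twist. The bound on the rank forces the eigenspaces with eigenvalue different from $1$ to be definite, and this lets us show that they vanish.
\item In Section \ref{sec:holo} we treat twists of finite order. As in Landesman--Litt \cite{LL1}, we deform to a variation of Hodge structure and use the rigidity of unitary representations. We then degenerate to a curve with two components and two nodes. The new ingredient is Lemma \ref{lem:node}. It shows that the limit Hodge structure does not depend on the position of the nodes, because a closed surface of genus at least two has no holomorphic affine connection. A related first-order obstruction appears in Keel's proof that the relative dualizing sheaf is not semiample in characteristic zero \cite{Keel}.
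\end{enumerate}

\para{Speculation.} The constants $100$ and $1/100$ come from the proof and are surely not optimal. Theorem \ref{thm:finite} suggests that much more is true.

\begin{question}
Is there a $c>1$ such that Theorem \ref{thm:main} holds for real rank at most $c^g$ when $g$ is large?
\end{question}

\section{Subsurfaces and boundary strata}\label{sec:setup}

Let $\Sigma=\Sigma_h^n$. Mapping classes fix the boundary pointwise. We write $T_c$ for the twist about a curve $c$, and $\Sigma-c$ for the surface cut along $c$. For $h\ge3$ the group $\Mod(\Sigma)$ is perfect and is generated by the nonseparating twists, which are all conjugate. See \cite{FM} for these facts, for the braid and lantern relations, and for the change of coordinates principle.

\para{Cutting along two curves.} A \emph{splitting} of $\Sigma$ is a pair of disjoint nonseparating curves $a,a'$ that cut $\Sigma$ into two pieces $Z_1,Z_2$ of genera $h_1,h_2\ge3$, where $\partial\Sigma\subset Z_1$ and $h_2$ is odd. Thus $h_1+h_2=h-1$. The surface $S_g$, $g\ge 20$, has a splitting with $h_1,h_2\ge(g-3)/2$. We call it \emph{balanced}. It satisfies
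\begin{equation}\label{eq:balanced}
h_i\ge 8,\qquad \lfloor h_i/3\rfloor\ge (g-7)/6 .
\end{equation}

Given a splitting, let $X\subset Z_1$ be the complement of a pair of pants in $Z_1$ bounded by $a$, $a'$ and a third curve. Let $K$ be the kernel of the map $\Mod(Z_1)\to\PMod_{h_1,n}$ that caps $a,a'$ with discs and $\partial\Sigma$ with marked discs. Then
\begin{equation}\label{eq:KX}
\Mod(Z_1)=K\cdot\Mod(X).
\end{equation}

\begin{lemma}\label{lem:gen}
Let $W$ be a subspace of a linear representation of $\Mod(\Sigma)$. If $W$ is preserved by $\Mod(Z_1)$ and fixed pointwise by $\Mod(\Sigma-X)$, then it is fixed pointwise by $\Mod(\Sigma)$.
\end{lemma}

\begin{proof}
The Humphries generators \cite[\S4.4]{FM} can be placed so that each curve lies in $X$ or in $\Sigma-X$, except for one curve that meets $\Sigma-X$ in a single nonseparating arc. After a change of coordinates, $Z_1$ is a neighborhood of the union of $X$ and this arc. So $\Mod(Z_1)$ and $\Mod(\Sigma-X)$ generate $\Mod(\Sigma)$, and $W$ is a subrepresentation. The twist $T_a\in\Mod(\Sigma-X)$ acts trivially on $W$ and normally generates $\Mod(\Sigma)$.
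\end{proof}

\para{Charts at the boundary.} We use the standard local description of $\Mbar_{h,n}$ \cite{ACG}. Consider a marked stable curve obtained by pinching curves $c_1,\dots,c_m$. Its Kuranishi space is a polydisc $B$, with a coordinate $t_i$ that smooths the $i$th node. The universal cover of $B-\{t_1\cdots t_m=0\}$ is an open set in Teichm\"uller space, and the deck group is generated by the $T_{c_i}$. We write $B_k\to B$ for the cover obtained by extracting $k$th roots of all the $t_i$. For fixed $k$, the $B_k$ are the charts of an orbifold with the same underlying space as $\Mbar_{h,n}$.

Pinching the curves of a splitting gives a stratum $\T(Z_1)\times\T(Z_2)$, where $\T(Z_1)=\T_{h_1,n+2}$ and $\T(Z_2)=\T_{h_2,2}$. The group $\Mod(Z_1)\times\Mod(Z_2)$ acts on it. Let $x,x'$ be the two nodes, viewed as points of the first component. Let $\partial_x,\partial_{x'}$ be nonzero tangent vectors to $\T(Z_1)$ that move these points on a fixed curve. They span the tangent spaces of the fibers of $\T(Z_1)\to\T_{h_1,n}$. These fibers are connected, and $K$ preserves each of them.

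\para{A complete curve in the stratum.} Since $h_2$ is odd, there is a Riemann surface $C$ of genus $h_2$ with a holomorphic involution $\sigma$ that has no fixed points. The map $y\mapsto(C,y,\sigma y)$ from $C$ to $\M_{h_2,2}$ lifts to a map $\widetilde C\to\T(Z_2)$ on the universal cover. We identify points of $\widetilde C$ with their images and fix $y_0\in\widetilde C$. Let $E\subset\Mod(Z_2)$ be the preimage of the image of $\pi_1(C)$ in $\PMod_{h_2,2}$. It contains $T_a$ and $T_{a'}$.

\begin{lemma}[\textbf{Moving a node}]\label{lem:node}
Fix $m\in\T(Z_1)$. For $y\in\widetilde C$, let $\eta_y$ be a cotangent vector to the Kuranishi space at the stable curve $(m,y)$. Suppose that $\eta$ is holomorphic in $y$ and invariant under $E$. Then $\eta_y(\partial_x)=\eta_y(\partial_{x'})=0$.
\end{lemma}

\begin{proof}
The cotangent space at a stable curve $Y$ with divisor of marked points $P$ is $H^0(Y,\Omega^1_Y\otimes\omega_Y(P))$, where $\Omega_Y^1$ is the sheaf of K\"ahler differentials. By invariance, $\eta$ is a holomorphic family of such sections, parametrized by $y\in C$.

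Fix a coordinate $z$ centered at $x$ on the first component. Let $\zeta$ be a local coordinate on $C$, and put $w=\zeta-\zeta(y)$. The node that joins $x$ to $y$ has local ring $\C\{z,w\}/(zw)$. There $\omega_Y$ has a generator $e$ that equals $dz/z$ on one branch and $-dw/w$ on the other. In $\Omega^1_Y$ we have $z\,dw=-w\,dz$, and this element is killed by $z$ and by $w$. So the germ of $\eta_y$ can be written uniquely as
\[ \big(A(z)\,dz+A'(w)\,dw+c\cdot w\,dz\big)\otimes e,\qquad c\in\C. \]
The numbers $c$ and $r=A(0)$ are holomorphic in $y$. On the first component $\eta_y$ is the quadratic differential $A(z)\,dz^2/z$, so $\eta_y(\partial_x)$ is a fixed nonzero multiple of $r$. Since $C$ is compact, $r$ is constant.

Take another coordinate $\zeta_1$ on $C$, and put $\lambda=d\zeta_1/d\zeta$. Then
\[ w_1=\lambda\,(w+\kappa w^2+\cdots),\qquad \kappa=\tfrac12\,\frac{d\log\lambda}{d\zeta},\qquad e_1=(1+\kappa w+\cdots)\,e . \]
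We have $A(z)(1-\kappa w+\cdots)\,dz=A(z)\,dz-\kappa r\cdot w\,dz$ and $w_1\,dz=\lambda w\,dz$. Hence $\lambda c_1=c-\kappa r$, that is,
\[ c\,d\zeta-c_1\,d\zeta_1=\frac r2\,d\log\frac{d\zeta_1}{d\zeta}. \]
If $r\neq0$, the local forms $(2/r)\,c\,d\zeta$ define a holomorphic connection on the tangent bundle of $C$. This is impossible, as that bundle has nonzero degree. So $\eta_y(\partial_x)=0$. The same argument applies at the node that joins $x'$ to $\sigma y$.
\end{proof}

\section{Topological results}\label{sec:top}

In this section we prove Theorem \ref{thm:herm}, assuming Theorems \ref{thm:finite} and \ref{thm:H1}, and deduce Theorem \ref{thm:main} and Corollary \ref{cor:fix}. The proof of Theorem \ref{thm:finite} will use only the conventions below and Lemma \ref{lem:dim} from this section.

\para{Projective representations.} Let $\rho:\Mod(\Sigma)\to\PGL(V)$, and let $Y\subset\Sigma$ be a connected subsurface of genus at least $3$. Let $M_Y\subset\SL(V)$ be the commutator subgroup of the preimage of $\rho(\Mod(Y))$ in $\GL(V)$. It is perfect and maps onto $\rho(\Mod(Y))$. A \emph{constituent} is a composition factor. We record some standard facts.

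\begin{enumerate}
\item[(P1)] If $f$ commutes with $\Mod(Y)$, then every lift of $\rho(f)$ commutes with $M_Y$, because the commutator is a character of $M_Y$. So for $Y_1,Y_2$ with disjoint interiors, $V$ is a representation of $M_{Y_1}\times M_{Y_2}$. Its constituents have the form $A\boxtimes B$.
\item[(P2)] The group $M_Y$ acts with determinant one on every subquotient. If all its constituents are trivial, then $M_Y$ is unipotent and perfect, hence trivial.
\item[(P3)] If $M_Y$ has a trivial constituent, then it contains no scalar other than $1$, so $\rho|_{\Mod(Y)}$ lifts to a linear representation. If moreover $\Sigma=S_g$ and $Y$ has genus at least $8$, then $\rho$ itself lifts. Indeed $H^2(\Mod(S_g),\C^*)\to H^2(\Mod(Y),\C^*)$ is injective by Harer stability \cite{Har2}.
\item[(P4)] If $c$ is a boundary curve of $Y$, then a lift of $\rho(T_c)$ to $M_Y$ is central in $M_Y$. By (P2), applied to its generalized eigenspaces, its eigenvalues are roots of unity (compare \cite{Bri1,AS}). So it has the form $s_c\exp N_c$, where $s_c$ has finite order, $N_c$ is nilpotent, and the two commute. The operator $N_c$ does not depend on the lift.
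\end{enumerate}

Let $\mu(V)$ be the largest number of eigenvalues of modulus greater than one of an element of $M_\Sigma$. If $V$ is irreducible and $\mu(V)=0$, then traces are bounded, so $V$ is unitary by Burnside's theorem. Therefore
\begin{equation}\label{eq:mult}
\mu(V)\ge\dim B\quad\text{if $A\boxtimes B$ is a constituent and $A$ is not unitary.}
\end{equation}
For an isometry of a Hermitian form, the sum of the expanding generalized eigenspaces is isotropic. So $\mu(V)\le g^2/40$ under either hypothesis of Theorem \ref{thm:herm}.

\para{Proof outline for Theorem \ref{thm:herm}.} In \S\ref{ss:bounds} we prove lower bounds for $\dim V$ and $\mu(V)$. In \S\ref{ss:infinite} we use them to show that the image of $N_a$ is fixed by $\Mod(S_g-a)$ and that the image of $s_a-1$ is definite. Together these facts force $s_a=1$, and the braid relation then identifies $V$.

\subsection{Lower bounds}\label{ss:bounds}

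\begin{lemma}\label{lem:dim}
Let $\Sigma$ have genus $h\ge3$, and let $V$ be a nontrivial projective representation of $\Mod(\Sigma)$.
\begin{enumerate}
\item We have $\dim V\ge h-1$.
\item If nonseparating twists act with finite order, then $\dim V\ge2^{\lfloor h/3\rfloor}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts are proved by induction on $h$, starting from $\dim V\ge2$.

(1) Let $h\ge4$ and let $a$ be nonseparating. A lift of $\rho(T_a)$ is not scalar, so it has a proper eigenspace. Hence $V$ is reducible under $M_{\Sigma-a}$. This group is nontrivial, so it has a nontrivial constituent. That constituent has dimension at least $h-2$ and less than $\dim V$.

(2) Let $h\ge6$, let $Y\cong\Sigma_3^1$ be a subsurface, and let $Y'$ be its complement. If some constituent $A\boxtimes B$ of $M_Y\times M_{Y'}$ has both factors nontrivial, we are done by induction. Suppose not. Both groups are nontrivial, so each has a trivial constituent, and each contains no scalar other than $1$.

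For a nonseparating curve $a$, choose a translate $Y_a$ of $Y$ that contains $a$. Let $\tau_a$ be the unique lift of $\rho(T_a)$ to $M_{Y_a}$. Two choices of $Y_a$ differ by an element of $\Mod(\Sigma-a)$, whose lifts commute with $\tau_a$ by (P1). So $\tau_a$ is well defined, and lifts of $f$ conjugate $\tau_a$ to $\tau_{f(a)}$.

Let $a\subset Y$ and $b\subset Y'$ be nonseparating. Then $\tau_a\in M_Y$ and $\tau_b\in M_{Y'}$. The operator $(\tau_a-1)(\tau_b-1)$ is diagonalizable and vanishes on every constituent, so it is zero. By conjugation,
\[ (\tau_a-1)(\tau_b-1)=0 \]
for all disjoint $a,b$ whose union has connected complement. Now choose a four-holed sphere in $Y$ with connected complement. The lantern relation $\tau_a\tau_b\tau_c\tau_d=\tau_x\tau_y\tau_z$ holds in $M_Y$. The six elements other than $\tau_a$ act trivially on $\Ima(\tau_a-1)$, so $\tau_a$ does too. Thus $(\tau_a-1)^2=0$, and $\tau_a=1$. Then $\rho$ is trivial, a contradiction.
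\end{proof}

\begin{lemma}\label{lem:mu}
Let $\Sigma$ have genus at least $8k$, where $k\geq 1$. If nonseparating twists act on a projective representation $V$ with infinite order, then $\mu(V)\ge k$.
\end{lemma}

\begin{proof}
Choose disjoint subsurfaces $Y_1,\dots,Y_k\cong\Sigma_8^1$. Suppose that all constituents of $M_{Y_i}$ are unitary. For two of them $A,A'$, the space $\Hom(A,A')$ is a unitary linear representation of $\Mod(Y_i)$. So all extensions between them split, by Theorem \ref{thm:H1}. Then $M_{Y_i}$ is relatively compact, and $N_a=0$ for nonseparating $a\subset Y_i$. This contradicts the hypothesis. So there is a $\gamma_i\in M_{Y_i}$ with an eigenvalue off the unit circle.

To a joint eigenvalue $(\lambda_1,\dots,\lambda_k)$ of the commuting $\gamma_i$, attach the vector $(\log|\lambda_i|)\in\R^k$. Consider a constituent $A_1\boxtimes\dots\boxtimes A_k$ in which $\gamma_i$ has an eigenvalue off the unit circle for exactly $j\geq 1$ indices $i$. By (P2) each of these $\gamma_i$ has two such eigenvalues on $A_i$. So the constituent contributes at least $2^j\ge2j$ nonzero vectors. In total there are at least $2k$ nonzero vectors, with multiplicity. For generic integers $n_i$, the product $\prod\gamma_i^{n_i}$ then has at least $2k$ eigenvalues off the unit circle. Either it or its inverse has at least $k$ outside the circle.
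\end{proof}

\subsection{Twists of infinite order}\label{ss:infinite}

\begin{proof}[Proof of Theorem \ref{thm:herm}]
For $g\ge100$ we have
\begin{equation}\label{eq:num}
\mu(V)\le\frac{g^2}{40}<\min\Big(\frac{(g-15)(g-2)}{32},\ 2^{(g-7)/6}\Big).
\end{equation}
If nonseparating twists have finite order, then $\rho$ is unitary by Theorem \ref{thm:finite}. So assume that $L_a=\Ima N_a$ is nonzero for nonseparating $a$. All curves named below are nonseparating. In the Hermitian case we choose the sign of the form $\langle\,,\rangle$ so that it has at most $g^2/40$ negative squares.

\para{Step 1: $\Mod(S_g-a)$ acts trivially on $L_a$.}
Let $k=\lfloor g/16\rfloor$. Let $Y_1\cong\Sigma_{8k}^1$ contain $a$, and let $Y_2$ be its complement, of genus at least $g/2$. Suppose that the $M_{Y_2}$-module $L_a$ has a nontrivial constituent $B$. The algebra spanned by $M_{Y_2}$ has an idempotent $e$ that has rank one on $B$ and kills all other simple modules. It commutes with $M_{Y_1}$, and the functor $W\mapsto eW$ is exact. So $eV$ is an $M_{Y_1}$-module, and $N_a(eV)=eL_a\ne0$. The multiplicity of a constituent $A$ in $eV$ equals that of $A\boxtimes B$ in $V$. By Lemmas \ref{lem:dim}(1) and \ref{lem:mu},
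\[ \mu(V)\ge\mu(eV)\dim B\ge k\Big(\frac g2-1\Big)\ge\frac{(g-15)(g-2)}{32}. \]
This contradicts \eqref{eq:num}. So $M_{Y_2}$ acts trivially on $L_a$.

By (P3) we may now take $\rho$ to be linear, and we drop it from the notation. The group $\Mod(S_g-a)$ preserves $L_a$ and is normally generated by a twist in $Y_2$. So it acts trivially on $L_a$. For $a,b$ disjoint or equal we get
\begin{equation}\label{eq:rel}
N_bN_a=0,\qquad s_bN_a=N_as_b=N_a,\qquad T_a=s_a+N_a .
\end{equation}
In the Hermitian case the $N_a$ are skew-adjoint, so $L_a\perp L_b$ for such $a,b$.

\para{Step 2: the space $D_a=\Ima(s_a-1)$ is zero or positive definite.}
Complete $a$ to a balanced splitting. Let $A\boxtimes B$ be a constituent of $D_a$ under $\Mod(Z_1)\times\Mod(Z_2)$. The twist $T_a$ belongs to both factors and acts on $A\boxtimes B$ by a scalar different from $1$. So $A$ and $B$ are both nontrivial. By \eqref{eq:rel}, $N_b$ vanishes on $D_a$ whenever $b$ is disjoint from $a$. Lemma \ref{lem:dim}(2), with \eqref{eq:balanced} and \eqref{eq:num}, gives $\dim A,\dim B>g^2/40$. By \eqref{eq:mult}, both $A$ and $B$ are unitary.

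If $\dim V\le g^2/40$, it follows that $D_a=0$. Otherwise we are in the Hermitian case. On an irreducible submodule of $D_a$, the form $\langle\,,\rangle$ is a real multiple of the invariant positive form. The multiple is positive, because the dimension exceeds the number of negative squares. We pass to the orthogonal complement in $D_a$ and repeat.

\para{Step 3: if $a$ meets $b$ once, then $s_a$ is the identity on $L_b$.}
By Step 2 we may assume that we are in the Hermitian case. Choose a curve $a'$ that is disjoint from $a$, meets $b$ once, and is not homologous to $a$. Then choose a curve $c$ that meets $a$ once and is disjoint from $b\cup a'$. Thus $c,a,b,a'$ is a chain.

Let $v\in L_b$, so that $\langle v,v\rangle=0$. The curves $T_a(b)=T_b^{-1}(a)$ and $T_{a'}(b)=T_b^{-1}(a')$ are disjoint. So $T_av\perp T_{a'}v$, and by \eqref{eq:rel}
\[ 0=\langle T_{a'}^{-1}T_av,v\rangle=\langle s_av,s_{a'}v\rangle+\langle(N_a-N_{a'})v,v\rangle . \]
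The last term is purely imaginary. So $\langle s_av,s_{a'}v\rangle$ has real part zero, and the vector $s_av-s_{a'}v$ is isotropic. This vector lies in $D_a+D_{a'}$. That space is an orthogonal sum of joint eigenspaces of $s_a$ and $s_{a'}$, each contained in $D_a$ or in $D_{a'}$. So it is positive definite, and $s_av=s_{a'}v$.

It follows that for every $\zeta\neq1$ the components of $v$ in the $\zeta$-eigenspaces of $s_a$ and of $s_{a'}$ are the same vector $w$. We have $T_aw=\zeta w$. Also $T_cw=w$, since $T_c$ fixes $v$ and commutes with $s_{a'}$. The relation $T_aT_cT_a=T_cT_aT_c$ gives $\zeta^2w=\zeta w$. So $w=0$.

\para{Step 4: identification of $V$.}
Let $a_0,\dots,a_{2g}$ be the Humphries curves. Any two meet at most once, and their intersection graph is a tree. Write $N_i=N_{a_i}$ and $L_i=L_{a_i}$. By Steps 1 and 3, $T_{a_i}v=v+N_iv$ for $v\in L_j$. So $\sum L_j$ is invariant, and hence equal to $V$. Thus $T_{a_i}=1+N_i$.

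If $a_i$ meets $a_j$, the braid relation reads
\[ N_i+N_iN_jN_i=N_j+N_jN_iN_j . \]
Both sides take values in $L_i\cap L_j$. This space is fixed by $\Mod(S_g-a_i)$ and $\Mod(S_g-a_j)$, which generate $\Mod(S_g)$, so it is zero. Therefore $N_i:L_j\to L_i$ is an isomorphism with inverse $-N_j$.

Orient the curves, and let $(\epsilon_{ij})$ be the skew-symmetric matrix with $T_{a_i}[a_j]=[a_j]+\epsilon_{ij}[a_i]$ in homology. Start from a nonzero vector in $L_0$ and move along the tree. This gives nonzero $v_j\in L_j$ with $N_iv_j=\epsilon_{ij}v_i$ for all $i,j$. The $v_j$ span an invariant subspace, hence all of $V$. Since $V$ has no invariant vectors, $\sum c_jv_j=0$ if and only if $\sum_j\epsilon_{ij}c_j=0$ for every $i$. The classes $[a_j]\in H_1(S_g,\C)$ have the same properties. So $v_j\mapsto[a_j]$ is an isomorphism of representations.
\end{proof}

\subsection{Simple Lie groups and symmetric spaces}

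\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $r$ be the real rank of $G$. By the classification of simple Lie groups, there is an irreducible algebraic embedding $G\to\PGL(V)$ of one of the following kinds.
\begin{itemize}
\item For $\SL_n$ over $\R$, $\C$ or the quaternions, $\Sp_{2n}$ over $\R$ or $\C$, and $\SO_n(\C)$, we have $\dim V\le2r+2$.
\item For $\SO(p,q)$, $\SU(p,q)$, $\Sp(p,q)$ and $\SO^*(2n)$, there is an invariant nondegenerate Hermitian form with at most $2r+1$ negative squares.
\item For the exceptional groups, $\dim V\le248$.
\end{itemize}
Since $\max(2r+2,248)\le g^2/40$, Theorem \ref{thm:herm} applies. The representation is not unitary, because compact linear groups are Zariski closed. So it is $H_1(S_g,\C)$. Passing to identity components of Zariski closures gives the result.
\end{proof}

\begin{lemma}\label{lem:closure}
Let $g\ge100$, and let $\Mod(S_g)$ act isometrically on a symmetric space of noncompact type and rank at most $g^2/100$. Let $H$ be the Zariski closure of the image, and $R$ its unipotent radical. Then $\Lie(H/R)$ is semisimple and has at most one noncompact simple ideal. Such an ideal is $\mathfrak{sp}(2g,\R)$, with $\Mod(S_g)$ acting through $\Psi$.
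\end{lemma}

\begin{proof}
By Remark \ref{rem:ivanov}, the identity component of $H$ has no abelian quotient of positive dimension. So $\Lie(H/R)$ is semisimple. Its real rank is at most $g^2/100$, and so is the number of its noncompact simple ideals. By Lemma \ref{lem:dim}(2), applied to the permutation representation, $\Mod(S_g)$ preserves each of them. It acts on each by inner automorphisms, since the outer automorphism group of a simple real Lie algebra is solvable. By Theorem \ref{thm:main} each of these actions is $\Psi$. Two such ideals would contradict Zariski density in their product.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fix}]
The rank is less than $g$, so $H/R$ is compact by Lemma \ref{lem:closure}. A Levi decomposition gives a transitive affine action of $H$ on the vector space $R/[R,R]$, with compact linear part. By Theorem \ref{thm:H1}, $\Mod(S_g)$ fixes a point of this space, and then so does $H$. Hence $R$ is trivial and $H$ is compact. Cartan's fixed point theorem finishes the proof.
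\end{proof}

\section{Holomorphic results}\label{sec:holo}

We now prove Theorems \ref{thm:finite} and \ref{thm:holo}.

\subsection{Results from Hodge theory}
A \emph{variation} means a polarized complex variation of Hodge structure. We use the following results.

\begin{enumerate}
\item[(H1)] (Mochizuki \cite[Theorem 10.5]{Moc}.) Let $Q$ be a smooth connected quasiprojective variety. Every connected component of $\Hom(\pi_1(Q),\GL_d(\C))$ contains the monodromy of a variation.
\item[(H2)] (Deligne \cite[1.13]{Del}; see also \cite[\S4.1]{LL2}.) A variation on $Q$ has semisimple monodromy and has the form $\bigoplus S_i\otimes E_i$. Here the $E_i$ are constant Hodge structures, and the $S_i$ are distinct irreducible local systems, each carrying a variation that is unique up to a shift of indices. In particular, isotypic components are subvariations, and on the unitary ones the Hodge decomposition is locally constant.
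\item[(H3)] (Griffiths \cite{Gri}, Schmid \cite[\S4]{Sch}.) A variation with trivial monodromy on the complement of some coordinate hyperplanes in a polydisc extends to a variation on the polydisc.
\item[(H4)] (Griffiths \cite[\S7]{Gri}.) The Chern form of $\bigotimes_i\det F^i$, for the Hodge metric, is semipositive. It vanishes on a tangent vector exactly when the derivative of the period map does.
\end{enumerate}

We also use Weil's criterion \cite{Weil}: if $H^1(\Lambda,\End U)=0$, then the conjugacy class of $U$ is open in $\Hom(\Lambda,\GL(U))$. The conjugacy class of a semisimple representation is also closed. So Theorem \ref{thm:H1} gives:

\begin{enumerate}
\item[(R)] For $h\ge8$, the conjugacy class of a unitary representation of $\Mod(\Sigma_h^n)$ is a connected component of the space of representations. Its character is an isolated point of the character variety.
\end{enumerate}

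\subsection{Twists of finite order}
Let $\rho$ be as in Theorem \ref{thm:finite}, and suppose for a contradiction that $\mu(V)<2^{(g-7)/6}$. Fix a balanced splitting, and put $\Lambda_i=\Mod(Z_i)$. By \eqref{eq:balanced}, \eqref{eq:mult} and Lemma \ref{lem:dim}(2), the restriction to $\Lambda_1\times\Lambda_2$ has the following property.

\begin{enumerate}
\item[$(\star)$] In each constituent $A\boxtimes B$, if one factor is not unitary, then the other is trivial.
\end{enumerate}

If some constituent is not unitary, then $\rho$ lifts to a linear representation by (P3). If all are unitary, we replace $V$ by $\End V$. In both cases we now have a \emph{linear} representation $\rho$ that is semisimple, is not unitary, satisfies $(\star)$, and kills $T_a^k$ for some $k\ge3$. We show that no such representation exists. The bound on $\mu$ is not used again.

\subsubsection{Deformation to a variation}

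\begin{lemma}\label{lem:clopen}
Property $(\star)$ defines an open and closed subset of $\Hom(\Lambda_1\times\Lambda_2,\GL_d(\C))$.
\end{lemma}

\begin{proof}
Let $\rho_j\to\rho_\infty$. Conjugate $\rho_j$ by a unitary matrix so that it is block triangular with irreducible diagonal blocks. Pass to a subsequence along which these unitary matrices converge and the block sizes are constant. Each diagonal block has a character $\alpha_j\boxtimes\beta_j$, and we may assume that $\alpha_j$ and $\beta_j$ have constant degrees. Restricting to $\Lambda_1$ and to $\Lambda_2$ shows that $\alpha_j\to\alpha$ and $\beta_j\to\beta$ in the character varieties. The character of $\rho_\infty$ is the sum over the blocks of the $\alpha\boxtimes\beta$.

A semisimple representation $\alpha\boxtimes\beta$ satisfies $(\star)$ exactly when $\Lambda_1$ acts trivially, or $\Lambda_2$ acts trivially, or both $\alpha$ and $\beta$ are unitary. These conditions pass from $(\alpha_j,\beta_j)$ to the limit. By (R), they also pass from the limit to $(\alpha_j,\beta_j)$ for large $j$.
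\end{proof}

Let $\M_g[k]$ be the level $k$ cover of $\M_g$, with deck group $G_k=\Sp(2g,\Z/k)$. Let $M^+$ be the normalization in $\M_g[k]$ of the locus of irreducible stable curves with at most one node. It is a smooth quasiprojective variety, with the charts $B_k$ along its boundary. By Serre \cite[\S20]{Ser}, $G_k$ acts freely on some simply connected smooth projective variety $W$. Put
\[ Q=(M^+\times W)/G_k. \]
The open part $(\M_g[k]\times W)/G_k$ has fundamental group $\Mod(S_g)$. So $\pi_1(Q)$ is the quotient of $\Mod(S_g)$ by the normal closure of $T_a^k$.

By (H1), we can deform $\rho$ to the monodromy of a variation on $Q$. The new representation kills $T_a^k$. It satisfies $(\star)$ by Lemma \ref{lem:clopen}, and it is not unitary by (R). We call it $\rho$ again. By (H2) the variation is constant along $W$. So we have a $\rho$-equivariant period map
\[ \Phi:\T_g\to\mathcal D. \]
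Point stabilizers in the period domain $\mathcal D$ are compact, so $\Phi$ is not constant. Let $\Mbar_g^{\,\circ}\subset\Mbar_g$ be the locus of stable curves with no separating node. By (H3), $\Phi$ extends to the charts $B_k$ at all points of $\Mbar_g^{\,\circ}$. In particular there is a $\Lambda_1\times\Lambda_2$-equivariant period map
\[ \Phi_0:\T(Z_1)\times\T(Z_2)\to\mathcal D . \]

\subsubsection{The limit does not depend on the nodes}

The group $\Lambda_i$ is the fundamental group of a smooth quasiprojective variety, the moduli space of curves of genus $h_i$ with nonzero tangent vectors at two distinct points. So (H2) applies to $\Phi_0$. By $(\star)$ we get a decomposition into subvariations
\[ V=V_0\oplus V_1\oplus V_2 . \]
Here $V_0$ is the sum of the unitary constituents, $V_1$ is the sum of the nonunitary ones on which $\Lambda_2$ acts trivially, and $V_2$ is the sum of the nonunitary ones on which $\Lambda_1$ acts trivially. The Hodge decomposition of $V_0$ is constant. For $i=1,2$, that of $V_i$ depends only on the point of $\T(Z_i)$. The twists $T_a,T_{a'}$ belong to both $\Lambda_1$ and $\Lambda_2$, so they act trivially on $V_1\oplus V_2$.

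\begin{lemma}\label{lem:const}
The Hodge filtration of $V_1$ is constant on the fibers of $\T(Z_1)\to\T_{h_1}$.
\end{lemma}

\begin{proof}
Fix $m\in\T(Z_1)$ and one step $F$ of the Hodge filtration. At a point $(m,y)$ with $y\in\widetilde C$, it equals $F_0\oplus F_1\oplus F_2$ with $F_i\subset V_i$. Only $F_2$ depends on $y$. For $i=0,1$, let $G_i$ be the complement of $F_i$ in $V_i$ given by the Hodge decomposition. Let $G_2$ be any complement of $F_2$ in $V_2$.

On the chart $B_k$ near $(m,y)$, the subspace $F$ is the graph of a linear map $\tau:\bigoplus F_j\to\bigoplus G_i$ that varies holomorphically. Let $\tau_{ij}:F_j\to G_i$ be its blocks. The twists $T_a,T_{a'}$ generate the deck group of $B_k\to B$. They preserve $F_0$ and $G_0$ and act trivially on $V_1\oplus V_2$. So for $i,j\in\{1,2\}$ the block $\tau_{ij}$ is a holomorphic function on the Kuranishi space $B$ itself. Moreover $\tau_{12}$ and $\tau_{21}$ vanish along the stratum.

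For $f\in F_1$, the vector $\tau_{11}f$ is the $G_1$-component of the unique element of $F$ that is congruent to $f$ modulo $G_0\oplus G_1\oplus G_2$. So the only choice on which $\tau_{11}$ depends is $G_2$. If $G_2$ is replaced by the graph of a map $\varphi:G_2\to F_2$, then $\tau_{11}$ is replaced by
\[ \tau_{11}+\tau_{12}\,(1-\varphi\tau_{22})^{-1}\varphi\,\tau_{21}. \]
The second term is holomorphic on $B$ and vanishes to second order along the stratum. So the differential of $\tau_{11}$ at $(m,y)$ does not depend on $G_2$.

We obtain a holomorphic family, over $\widetilde C$, of cotangent vectors with values in the fixed space $\Hom(F_1,G_1)$. It is invariant under $E\subset\Lambda_2$, because $\Lambda_2$ acts trivially on $V_1$ and preserves $V_2$, $F_0$ and $G_0$. Lemma \ref{lem:node}, applied to each matrix entry, gives $\partial_x\tau_{11}=\partial_{x'}\tau_{11}=0$ at $(m,y)$. Along the stratum, the graph of $\tau_{11}$ is $F\cap V_1$. As $m$ was arbitrary, the lemma follows.
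\end{proof}

\begin{lemma}\label{lem:V1}
We have $V_1=0$.
\end{lemma}

\begin{proof}
Let $X$ and $K$ be as in \eqref{eq:KX}. By Lemma \ref{lem:const}, $K$ fixes the point $\Phi_0(m,y_0)\in\mathcal D$. So $\rho(K)$ has compact closure.

Let $H_1$ and $H_X$ be the Zariski closures of $\rho(\Lambda_1)$ and $\rho(\Mod(X))$. The algebra $\Lie H_1$ is reductive by (H2), hence semisimple by Remark \ref{rem:ivanov}. Write it as $\mathfrak n\oplus\mathfrak c$, the sum of its noncompact and of its compact simple ideals. The closure of $\rho(K)$ is a compact normal subgroup of $H_1$, so its Lie algebra lies in $\mathfrak c$. By \eqref{eq:KX}, the projection $\Lie H_X\to\mathfrak n$ is onto. By Levi's theorem it has a section. Every homomorphism $\mathfrak n\to\mathfrak c$ is zero, so $\mathfrak n\subset\Lie H_X$.

Thus $\mathfrak n\subset\End V$ is normalized by $\Lambda_1$ and centralized by $\Mod(S_g-X)$. By Lemma \ref{lem:gen}, applied to its complex span, $\mathfrak n$ is centralized by $\Mod(S_g)$, and so by $H_1$. Hence $\mathfrak n=0$. Then $H_1$ is compact, and $V$ has no nonunitary constituent under $\Lambda_1$.
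\end{proof}

\subsubsection{Finishing the proof via complete curves}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $\theta$ be the form of (H4) for $\Phi$. It is invariant under $\Mod(S_g)$ and smooth on the charts $B_k$. So it defines a class in $H^2(\Mbar_g^{\,\circ},\R)$. By Harer \cite{Har1}, this space is spanned by the Hodge class $\lambda$ and the boundary class $\delta_0$. Write $[\theta]=\alpha\lambda+\beta\delta_0$.

Gluing in the fixed curve $y_0$ gives a map $\M_{h_1,2}\to\Mbar_g^{\,\circ}$. By Lemma \ref{lem:V1}, the map $\Phi_0(\cdot,y_0)$ is constant, so $\theta$ pulls back to zero. Hence
\[ \alpha\lambda-\beta(\psi_x+\psi_{x'})=0\quad\text{in }H^2(\M_{h_1,2},\R). \]
The classes $\lambda,\psi_x,\psi_{x'}$ are linearly independent \cite{Har1,AC}. So $[\theta]=0$.

A semipositive form with zero class vanishes on every complete curve. The boundary of the Satake compactification of $\M_g[k]$ has codimension at least two, so any two points of $\M_g[k]$ lie on a connected complete curve. By (H4), $\Phi$ is constant along the lifts of such curves. Its image therefore lies in one orbit of the countable group $\Mod(S_g)$, and $\Phi$ is constant. This is a contradiction.
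\end{proof}

\subsection{Maps to bounded symmetric domains}

\begin{proof}[Proof of Theorem \ref{thm:holo}]
Each point of $D$ determines a circle subgroup of $\Aut(D)$, and so a polarized real Hodge structure of weight zero on $\Lie\Aut(D)$. Through $F$ these form a variation on a smooth finite cover of $\M_g$. Let $H$ be the identity component of the Zariski closure of its monodromy. After passing to a further cover, the monodromy lies in $H$.

By (H2), $H$ is reductive. So it is the identity component of the group that fixes all $H$-invariant tensors. Also by (H2), these tensors form constant Hodge substructures. Hence the circles attached to points of $F(\T_g)$ normalize $H$, and the derivative of $F$ is tangent to the $H$-orbits. So $F(\T_g)$ lies in a single orbit $O$, which is a totally geodesic complex submanifold of $D$ and is the symmetric space of $H$.

Since $F$ is not constant, Lemma \ref{lem:closure} identifies $O$ with the symmetric space of $\PSp(2g,\R)$, on which the monodromy acts through $\Psi$. This space has two invariant complex structures. They identify it with the space of Hodge structures of weight one on $H^1(S_g,\R)$ that are polarized by the intersection form, or by its negative. In either case $F$ defines a variation of weight one on the irreducible local system $H^1(S_g,\C)$. By the uniqueness in (H2), it is the usual one. Thus $O\cong\HH_g$, and $F:\T_g\to O$ is $J$.
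\end{proof}

\section{Appendix}

Here we prove Theorem \ref{thm:H1}. The proof uses only Section \ref{sec:setup}. Put $\Sigma=\Sigma_h^n$ and $\Lambda=\Mod(\Sigma)$, and suppose that $H^1(\Lambda,U)\ne0$. We view cocycles as affine isometric actions on $U$ with the given linear part.

\begin{lemma}\label{lem:affine}
There is a $k\ge1$ such that, in every such affine action, $T_c^k$ acts trivially for all curves $c$, including boundary curves.
\end{lemma}

\begin{proof}
The curve $c$ lies in the boundary of a component $Y$ of $\Sigma-c$ of genus at least $3$. The group $\Mod(Y)$ is perfect and $T_c$ is central in it. So $T_c$ has determinant one on each of its eigenspaces in $U$. Hence $T_c^k$ has trivial linear part for $k=(\dim U)!$. It is then the translation by a vector in $U^{\Mod(Y)}$. The projection of the cocycle to $U^{\Mod(Y)}$ is a homomorphism on $\Mod(Y)$, so it is zero.
\end{proof}

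\begin{lemma}\label{lem:F}
After possibly replacing $U$ by its complex conjugate and $k$ by a multiple, there is a nonconstant holomorphic map $F:\T_{h,n}\to U$ that is equivariant for an affine action of $\Lambda$ with linear part $U$. It extends holomorphically to every chart $B_k$.
\end{lemma}

\begin{proof}
By Selberg's lemma, there is a normal subgroup $\Gamma\subset\Lambda$ of finite index whose image in $\GL(U)$ is torsion free. We may assume that $\Gamma$ acts trivially on the mod $3$ homology of the capped surface. We enlarge $k$ so that all $T_c^k$ lie in $\Gamma$. In an affine action, a multitwist in $\Gamma$ has finite order by Lemma \ref{lem:affine}. So it has trivial linear part, and hence acts trivially.

The quotient $M=\T_{h,n}/\Gamma$ is a smooth quasiprojective variety, and $\pi_1(M)$ is the quotient of $\Gamma$ by boundary multitwists. Let $\widehat M$ be a smooth projective compactification of $M$ with normal crossings boundary. Because of the level $3$ structure, the family of curves has stable reduction along each boundary divisor without base change \cite{DM}. So loops around these divisors are multitwists. Therefore $U$ extends to a unitary local system on $\widehat M$, and $H^1(\Lambda,U)$ embeds in the $\Lambda$-invariant part of $H^1(\widehat M,U)\subset H^1(M,U)$.

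By Hodge theory, $H^1(\widehat M,U)$ is the direct sum of $H^0(\widehat M,\Omega^1\otimes U)$ and the conjugate of $H^0(\widehat M,\Omega^1\otimes\overline U)$, and these forms are closed. The two summands are birational invariants, so $\Lambda$ preserves them. After possibly conjugating $U$, we obtain a nonzero invariant closed holomorphic $1$-form with values in $U$. Let $F$ be a primitive of its lift to $\T_{h,n}$.

The map from $B_k$ to $\widehat M$ is meromorphic, so it is holomorphic outside a set of codimension two. By Hartogs' theorem the form extends to $B_k$, and so does $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:H1}]
Choose a splitting with $h_2=3$, so that $h_1=h-4\ge4$. Let $F_0:\T(Z_1)\times\T(Z_2)\to U$ be the boundary value of $F$.

\para{Step 1: $F_0(\cdot,y_0)$ does not depend on the nodes.}
Fix $m\in\T(Z_1)$. The map $y\mapsto\partial_xF_0(m,y)$ from $\widetilde C$ to $U$ is holomorphic and is equivariant for the linear action of $E$. Its squared norm is a subharmonic function on the compact curve $C$. So the map is constant, equal to an $E$-invariant vector $u$.

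The function $f=\langle F,u\rangle$ changes by an additive constant under each element of $E$. For $T_a$ and $T_{a'}$ the constant is zero, by Lemma \ref{lem:affine}. So $f$ is holomorphic on the Kuranishi spaces at the points $(m,y)$, and $df$ is $E$-invariant. Lemma \ref{lem:node} gives $\|u\|^2=\partial_xf=0$. The same holds for $\partial_{x'}$. Hence $F_0(\cdot,y_0)$ factors through $\T_{h_1,n}$, and $K$ fixes its image pointwise.

\para{Step 2: $\Mod(Z_1)$ has a fixed point in $U$.}
Inside the affine span of that image, choose a minimal nonempty $\Mod(X)$-invariant affine subspace $A$. Let $U_1$ be its direction. By Step 1 and \eqref{eq:KX}, $\Mod(Z_1)$ preserves $A$, and so it preserves $U_1$.

Let $\gamma\in\Mod(\Sigma-X)$. The affine map $A\to U$ given by $v\mapsto\gamma v-v$ carries the affine action of $\Mod(X)$ to the linear one. The point of its image closest to the origin is fixed by $\Mod(X)$. The preimage of this point is an invariant affine subspace, so it is all of $A$. Thus the map is constant, which means that the linear part of $\gamma$ is the identity on $U_1$.

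By Lemma \ref{lem:gen}, $\Lambda$ acts trivially on $U_1$. So the perfect group $\Mod(Z_1)$ acts on $A$ by translations, hence trivially. Let $v_0\in A$.

\para{Step 3: $F$ is constant.}
The form $\theta=i\partial\bar\partial\|F-v_0\|^2$ is semipositive and $\Lambda$-invariant, and it is smooth on every chart $B_k$. So it defines a class in $H^2(\Mbar_{h,n},\R)$. Gluing in the fixed curve $y_0$ gives a map
\[ \xi:\Mbar_{h-4,n+2}\to\Mbar_{h,n}. \]
By Step 2, the potential $\|F-v_0\|^2$ is single valued on $\Mbar_{h-4,n+2}$. So $\xi^*[\theta]=0$.

We claim that $\xi^*$ is injective on $H^2$. In genus at least $3$, the second cohomology of the moduli space of stable pointed curves has a basis formed by $\lambda$, the $\psi_i$, the class $\delta_0$, and the classes of the separating boundary divisors \cite{AC}. The classes $\lambda$ and $\psi_i$ pull back to the classes with the same names. The class $\delta_0$ pulls back to $\delta_0-\psi_x-\psi_{x'}$ plus separating boundary classes.

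Now let $\Delta$ be a separating boundary divisor of $\Mbar_{h,n}$. It pulls back to a positive combination of those separating divisors whose node becomes a node of type $\Delta$ after gluing. Different $\Delta$ give disjoint sets of divisors. Each set is nonempty, because one side of a node of type $\Delta$ has genus at most $h/2\le h-4$. So the pullbacks of the basis elements are linearly independent, which proves the claim.

Thus $[\theta]=0$, and $\theta$ vanishes on every complete curve in $\Mbar_{h,n}$ that meets the interior. Such curves pass through a general point in every direction. So $dF=0$, contrary to Lemma \ref{lem:F}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} J.~Aramayona and J.~Souto, \emph{Rigidity phenomena in the mapping class group}, in Handbook of Teichm\"uller Theory, Vol.~VI, Eur. Math. Soc., 2016.

\bibitem{AC} E.~Arbarello and M.~Cornalba, \emph{Calculating cohomology groups of moduli spaces of curves via algebraic geometry}, Publ. Math. IH\'ES \textbf{88} (1998).

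\bibitem{ACG} E.~Arbarello, M.~Cornalba and P.~Griffiths, \emph{Geometry of algebraic curves, Volume II}, Springer, 2011.

\bibitem{Bre} T.~Brevidelli, \emph{On the kernels of mapping class group representations of dimension at most $g(g-1)$}, arXiv:2612.01997.

\bibitem{Bri1} M.~Bridson, \emph{Semisimple actions of mapping class groups on CAT(0) spaces}, arXiv:0908.0685.

\bibitem{Bri2} M.~Bridson, \emph{On the dimension of CAT(0) spaces where mapping class groups act}, arXiv:0908.0690.

\bibitem{Del} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987.

\bibitem{DM} P.~Deligne and D.~Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem{Farb} B.~Farb, \emph{Global rigidity of the period mapping}, preprint, 2021. See also arXiv:2302.06369, Theorem 1.1.

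\bibitem{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FH} J.~Franks and M.~Handel, \emph{Triviality of some representations of $\mathrm{MCG}(S_g)$ in $\GL(n,\C)$, $\mathrm{Diff}(S^2)$ and $\mathrm{Homeo}(\mathbb T^2)$}, Proc. Amer. Math. Soc. \textbf{141} (2013).

\bibitem{Gri} P.~Griffiths, \emph{Periods of integrals on algebraic manifolds, III}, Publ. Math. IH\'ES \textbf{38} (1970).

\bibitem{Har1} J.~Harer, \emph{The second homology group of the mapping class group of an orientable surface}, Invent. Math. \textbf{72} (1983).

\bibitem{Har2} J.~Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. \textbf{121} (1985).

\bibitem{Hol} A.~Holden, \emph{Virtual abelianizations of mapping class groups via handlebody groups}, arXiv:2612.34845.

\bibitem{KSZZ} J.~Kaufmann, N.~Salter, Z.~Zhang and X.~Zhong, \emph{Linear representations of the mapping class group of dimension at most $3g-3$}, preprint, 2025.

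\bibitem{Keel} S.~Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. \textbf{149} (1999).

\bibitem{Kor} M.~Korkmaz, \emph{Low-dimensional linear representations of mapping class groups}, J. Topol. \textbf{16} (2023).

\bibitem{LL1} A.~Landesman and D.~Litt, \emph{Canonical representations of surface groups}, Ann. of Math. \textbf{199} (2024).

\bibitem{LL2} A.~Landesman and D.~Litt, \emph{Geometric local systems on very general curves and isomonodromy}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem{LW} M.~Larsen and Z.~Wang, \emph{Density of the SO(3) TQFT representation of mapping class groups}, Comm. Math. Phys. \textbf{260} (2005).

\bibitem{MR} G.~Masbaum and A.~Reid, \emph{All finite groups are involved in the mapping class group}, Geom. Topol. \textbf{16} (2012).

\bibitem{Moc} T.~Mochizuki, \emph{Kobayashi--Hitchin correspondence for tame harmonic bundles and an application}, Ast\'erisque \textbf{309} (2006).

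\bibitem{Mor} N.~H.~Morris, \emph{Rigidity for families of abelian varieties over $\M_{g,n}$}, arXiv:2611.18959.

\bibitem{Sch} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973).

\bibitem{Ser} J.-P.~Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, in Symposium internacional de topolog\'ia algebraica, Mexico City, 1958.

\bibitem{Weil} A.~Weil, \emph{Remarks on the cohomology of groups}, Ann. of Math. \textbf{80} (1964).

\end{thebibliography}
\end{document}
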